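\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\rr}{{\mathbb R}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\calf}{{\mathcal F}}
\newcommand{\caln}{{\mathcal N}}
\newcommand{\calm}{{\mathcal M}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\whm}{\widehat{\mu}}

\begin{document}

\title{Fourier decay on sets of badly approximable vectors and matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Bad(m,n)$ be the set of badly approximable $m\times n$ matrices.
We prove that $\Bad(m,n)$ has positive Fourier dimension for all $m$ and $n$,
extending Kaufman's theorem for $m=n=1$. For vectors in $\rr^d$ we obtain the
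lower bound $\max\big(\frac{d}{d+2},\frac{2(d-1)}{d+3}\big)$, which determines
the Fourier dimension to within $O(1/d)$.
\end{abstract}

\section{Introduction}

\begin{definition}
A matrix $X\in\rr^{m\times n}$ is {\em badly approximable} if there is a $c>0$ such that
\begin{equation}\label{e-bad}
|q|^n\,|Xq-p|^m\geq c\quad\hbox{for all }p\in\zz^m,\ q\in\zz^n\setminus\{0\}.
\end{equation}
We write $\Bad(m,n)$ for the set of such matrices.
\end{definition}

The set $\Bad(1,1)$ consists of the irrationals with bounded partial quotients,
and $\Bad(d,1)$ is the set of badly approximable vectors in $\rr^d$.
Each $\Bad(m,n)$ has Lebesgue measure zero, but Schmidt \cite{schmidt} proved that
its Hausdorff dimension is $mn$.

Much less is known about its Fourier dimension. Put $e(t)=e^{2\pi it}$,
$\langle\xi,X\rangle=\mathrm{tr}(\xi^{\top}X)$ and
$\whm(\xi)=\int e(-\langle\xi,X\rangle)\,d\mu(X)$. The {\em Fourier dimension}
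$\dim_F(E)$ of $E\subset\rr^{m\times n}$ is the supremum of those $\beta\in[0,mn]$
for which some probability measure $\mu$, supported on a compact subset of $E$, obeys
$|\whm(\xi)|\leq C(1+|\xi|)^{-\beta/2}$.

In 1980, Kaufman \cite{kaufman} proved that $\dim_F\Bad(1,1)>0$. His measures
have had many uses. They show that there are normal numbers with bounded partial quotients,
which answers a question of Montgomery \cite{montgomery}, and they underlie the work of
Pollington and Velani \cite{PV} on Littlewood's conjecture. Queff\'elec and Ramar\'e
\cite{QR} refined the argument, and their exponent gives $\dim_F\Bad(1,1)\geq 2/9$.
For $mn>1$, Hambrook and Yu \cite{HY} showed that the Fourier dimension of $\Bad(m,n)$
is smaller than its Hausdorff dimension. As far as we know, it has remained open whether
Kaufman's theorem holds for any pair with $mn>1$, even for vectors in the plane.

Our main theorem shows that it holds for every pair.

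\begin{theorem}\label{thm-main}
For all $m,n\geq1$ there is a $\beta_0=\beta_0(m,n)>0$ with the following property.
Given $\alpha_0<mn$ and $\beta<\beta_0$, there is a probability measure $\mu$,
supported on a compact subset of $\Bad(m,n)$, such that

\medskip
(A) $\mu(B(X,r))\leq C_1r^{\alpha_0}$ for all $X$ and all $0<r\leq 1$,

\medskip
(B) $|\whm(\xi)|\leq C_2(1+|\xi|)^{-\beta/2}$ for all $\xi\in\rr^{m\times n}$.

\medskip\noindent
For vectors, we may take
$$\beta_0(d,1)=\max\Big(\frac{d}{d+2},\ \frac{2(d-1)}{d+3}\Big).$$
\end{theorem}

\begin{corollary}\label{cor-dim}
For all $m,n,d\geq 1$ we have $0<\dim_F\Bad(m,n)\leq \frac{2mn}{m+n}$, and
$$2-\frac{8}{d+3}\ \leq\ \dim_F\Bad(d,1)\ \leq\ 2-\frac{2}{d+1}.$$
\end{corollary}

\begin{corollary}\label{cor-normal}
The set of $X\in\Bad(m,n)$ such that $(b^jX)_{j\geq1}$ is equidistributed in
$\rr^{m\times n}/\zz^{m\times n}$ for every integer $b\geq2$ has Hausdorff dimension $mn$.
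\end{corollary}

The upper bound in Corollary \ref{cor-dim} is in essence due to Hambrook and Yu.
We include a short proof, since conventions for the Fourier dimension of a non-closed set vary.
For $d=1$, Theorem \ref{thm-main} gives $\dim_F\Bad(1,1)\geq1/3$, which improves on
$2/9$, the best bound known to us. We do not determine the exact Fourier dimension in any case.
In particular, we do not know whether $\dim_F\Bad(1,1)=1$.

We now explain why higher dimensions are different. Kaufman's measures are built from a
finite system of M\"obius maps of the line. Later work on Fourier decay, such as that of
Jordan and Sahlsten \cite{JS} and Bourgain and Dyatlov \cite{BD}, also starts from a
conformal system. When $mn>1$, the group $SL_{m+n}(\zz)$ still acts on $\Bad(m,n)$, but the
action is not conformal. Long compositions of a fixed set of maps will in general become
arbitrarily distorted, and the limit set need not lie in $\Bad(m,n)$. The constructions of
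Schmidt \cite{schmidt} and of Kleinbock and Margulis \cite{KM1} avoid this by adapting each
step to the current position in the space of lattices. The cost is that different pieces of
the resulting Cantor set are no longer copies of one another.

Our approach has a parallel in the work of {\L}aba and Pramanik \cite{LP} on arithmetic
progressions in fractal sets, which in turn draws on Green \cite{green} and
Mockenhaupt \cite{mock}. Their key idea is that a measure of dimension $\alpha$ close to
the ambient dimension $D$ can be treated like a dense set. An $L^2$ restriction estimate
shows that at frequency $N$ this costs only a factor $N^{O(D-\alpha)}$, and any fixed power
gain will absorb that factor once $\alpha$ is close enough to $D$. In \cite{LP} the gain comes
from an assumed Fourier decay. Here Fourier decay is the conclusion, and the gain comes from
arithmetic. We majorize the pieces of our Cantor set by the full family of integer matrices
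of the same size, prove a restriction estimate for that family, and let $\alpha\to D$.
The plan of cutting the measure at a scale depending on $\xi$ and averaging over the pieces
is Kaufman's.

For this to work, many pieces must be images of the same measure. We arrange this by
rounding the lattice in the Kleinbock--Margulis construction to a finite net at each step,
as in the shadowing of pseudo-orbits. The rounding errors are summable, so the distortion
stays bounded, while the exponentially many pieces at step $k$ fall into only $k^{O(1)}$ types.

We write $D=mn$. The symbol $|\cdot|$ denotes the operator norm of a matrix, which for
vectors is the Euclidean norm, and $U$ is the closed unit ball of $\rr^{m\times n}$.
The notation $A\lesssim B$ or $A=O(B)$ means that $|A|\leq CB$. Outside Section
\ref{sec-cor}, the constant $C$ depends only on $m$, $n$ and the number $L$ in
Proposition \ref{prop-measure}.

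\section{Outline of the proof of Theorem \ref{thm-main}}

Let $G=SL_{m+n}(\rr)$ and $\Gamma=SL_{m+n}(\zz)$. A block matrix $g\in G$ acts on
$Y\in\rr^{m\times n}$ by
$$g(Y)=(g_{11}Y+g_{12})(g_{21}Y+g_{22})^{-1},$$
whenever the inverse exists. The elements
$$u_X=\begin{pmatrix}I_m&X\\0&I_n\end{pmatrix},\qquad
a_t=\begin{pmatrix}t^{n/(m+n)}I_m&0\\0&t^{-m/(m+n)}I_n\end{pmatrix}$$
act by $Y\mapsto Y+X$ and $Y\mapsto tY$. The stabilizer $P$ of $0$ consists of the matrices
$$E=\begin{pmatrix}E_1&0\\E_3&E_2\end{pmatrix}\in G.$$
We fix the compact set $\Omega=\{g\in G:\ |g-I|\leq1/2\}$, and a small constant
$\epsilon_0>0$ depending only on $m$ and $n$.

\begin{proposition}\label{prop-measure}
There are arbitrarily small $\eta>0$ for which the following holds with $\alpha=D-\eta$.
There are a number $L>1$ and a probability measure $\mu$, supported on a compact subset of
$\Bad(m,n)\cap U$, such that for each $k\geq1$, with $T=L^k$,
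\begin{equation}\label{e-decomp}
\mu=T^{-\alpha}\sum_{g\in\caln_k}\ \sum_{F\in\calf_{k,g}}F_*\nu_{k,g}.
\end{equation}
Here:
\begin{enumerate}
\item[(i)] $\caln_k\subset\Omega$, $\#\caln_k\lesssim k^{2(m+n)^2}$,
$\calf_{k,g}\subset\Gamma g^{-1}$ and $\#\calf_{k,g}\leq T^D$.
\item[(ii)] $\mu$ and all $\nu_{k,g}$ are probability measures on $U$ which give
mass $O(r^\alpha)$ to every ball of radius $r$.
\item[(iii)] The sets $F(U)$, $F\in\calf_{k,g}$, lie in $\frac13U$ and are at distance
$\gtrsim T^{-1}$ from each other.
\item[(iv)] For $F\in\calf_{k,g}$ and $Y\in U$, we have
\begin{equation}\label{e-cocycle}
Fu_Y=u_{F(Y)}\,a_T^{-1}E,\quad\hbox{where }E=E(F,Y)\in P,\ \ |E-I|\leq\epsilon_0.
\end{equation}
\end{enumerate}
\end{proposition}

Fix $k$, $g\in\caln_k$ and $\xi\neq0$, and put
$$\rho=\frac{|\xi|}{T},\qquad I_F=\int e(-\langle\xi,F(Y)\rangle)\,d\nu_{k,g}(Y).$$
If $Y$ and $Y+Z$ lie in $U$, then (\ref{e-cocycle}) gives
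\begin{equation}\label{e-local}
F(Y+Z)-F(Y)=T^{-1}E_1Z(I+\theta Z)^{-1}E_2^{-1},\qquad \theta=E_2^{-1}E_3.
\end{equation}
Hence
\begin{equation}\label{e-phase}
\langle\xi,F(Y+Z)-F(Y)\rangle=\langle\omega,Z(I+\theta Z)^{-1}\rangle,
\qquad\omega=T^{-1}E_1^{\top}\xi\,(E_2^{-1})^{\top}.
\end{equation}
The matrices $\theta=\theta(F,Y)$ and $\omega=\omega(F,Y)$ obey
$|\theta|\leq2\epsilon_0$ and $\rho/2\leq|\omega|\leq2\rho$. They determine the phase
of $I_F$ up to an additive constant. For $\calf\subset\calf_{k,g}$ and $\Lambda\geq1$,
we measure how often the same phase is repeated by
$$\calm(\calf,\Lambda)=\sup_{Y,\theta_0,\omega_0}
\#\Big\{F\in\calf:\ |\theta(F,Y)-\theta_0|\leq\frac1\Lambda,\ \
|\omega(F,Y)-\omega_0|\leq\frac\rho\Lambda\Big\}.$$

The analytic part of the proof is the following restriction estimate.

\begin{proposition}\label{prop-restriction}
If $\calf\subset\calf_{k,g}$ and $1\leq\Lambda\leq\rho$, then
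$$\sum_{F\in\calf}|I_F|^2\lesssim\calm(\calf,\Lambda)\,\Lambda^{D}\rho^{\eta}.$$
\end{proposition}

The arithmetic part consists of bounds on $\calm$. Their exponents do not depend on $\eta$.

\begin{proposition}\label{prop-matrices}
There is a $\lambda>0$, depending only on $m$ and $n$, such that for $\Lambda=T^\lambda$,
$$\calm(\calf_{k,g},\Lambda)\lesssim T^D\Lambda^{-D-1}.$$
\end{proposition}

\begin{proposition}\label{prop-vectors}
Let $(m,n)=(d,1)$ and $H=T^{1/(d+1)}$.

\smallskip
(a) We have $\calm(\calf_{k,g},H)\lesssim T^dH^{-2d}$.

\smallskip
(b) If $d\geq3$, there is a function $\kappa:\calf_{k,g}\to[1,\infty]$, depending on $\xi$,
such that for $1\leq K\leq2H$,
\begin{equation}\label{e-res1}
\#\{F:\ \kappa(F)\leq K\}\lesssim T^dK^2H^{1-d},
\end{equation}
\begin{equation}\label{e-res2}
\calm\big(\{F:\ \kappa(F)>K\},\,HK\big)\lesssim T^d(HK)^{1-2d}.
\end{equation}
\end{proposition}

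\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $\mu$ be as in Proposition \ref{prop-measure}. Then (A) holds if $\eta$ is small.
For (B), we may assume that $|\xi|$ is large. Put
$S(\calf)=T^{-D}\sum_{F\in\calf}|I_F|$. By (\ref{e-decomp}) and (i), for every $k\geq 1$,
\begin{equation}\label{e-start}
|\whm(\xi)|\lesssim k^{2(m+n)^2}\,T^{\eta}\max_{g\in\caln_k}S(\calf_{k,g}).
\end{equation}
If $1\leq\Lambda\leq\rho$, the Cauchy--Schwarz inequality and Proposition
\ref{prop-restriction} give
\begin{equation}\label{e-cs}
S(\calf)\lesssim\rho^{\eta}\Big(\frac{\#\calf}{T^D}\Big)^{1/2}
\Big(\frac{\Lambda^D\calm(\calf,\Lambda)}{T^D}\Big)^{1/2}.
\end{equation}
We make three choices of $k$.

First, let $k$ be the largest integer with $T^{1+\lambda}\leq|\xi|$. Then
$\Lambda=T^\lambda\leq\rho$, and Proposition \ref{prop-matrices} gives
$$S(\calf_{k,g})\lesssim\rho^\eta T^{-\lambda/2}
\lesssim\rho^\eta|\xi|^{-\frac{\lambda}{2(1+\lambda)}}.$$

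Next, let $(m,n)=(d,1)$, and let $k$ be the largest integer with $H^{d+2}\leq|\xi|$.
Then $H\leq\rho$, and Proposition \ref{prop-vectors}(a) gives
$$S(\calf_{k,g})\lesssim\rho^\eta H^{-d/2}\lesssim\rho^\eta|\xi|^{-\frac{d}{2(d+2)}}.$$
This is all that is claimed for $d\leq2$.

Finally, let $d\geq3$, and let $k$ be the largest integer with $H^{d+3}\leq|\xi|$,
so that $H^2\leq\rho$. We split $\calf_{k,g}$ according to the size of $\kappa$.
Since $|I_F|\leq1$, (\ref{e-res1}) gives $S(\{\kappa\leq1\})\lesssim H^{1-d}$.
For dyadic $K$ with $1\leq K\leq H$, we use (\ref{e-cs}) with $\Lambda=HK$, together with
(\ref{e-res1}) and (\ref{e-res2}):
$$S(\{K<\kappa\leq2K\})\lesssim\rho^\eta\,(K^2H^{1-d})^{1/2}(HK)^{(1-d)/2}
\leq\rho^\eta H^{1-d}.$$
Similarly, (\ref{e-cs}) with $\Lambda=H^2$ gives
$S(\{\kappa>H\})\lesssim\rho^\eta H^{1-d}$. Therefore
$$S(\calf_{k,g})\lesssim\rho^\eta\,|\xi|^{-\frac{d-1}{d+3}}\log|\xi|.$$

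In each case $T,\rho\leq|\xi|$ and $k\lesssim\log|\xi|$. Thus (\ref{e-start}) yields
$|\whm(\xi)|\leq C|\xi|^{-\beta_0/2+3\eta}$, where $\beta_0$ equals
$\frac{\lambda}{1+\lambda}$, $\frac{d}{d+2}$ and $\frac{2(d-1)}{d+3}$ respectively.
Since $\beta_0$ does not depend on $\eta$, (B) follows on taking $\eta$ small.
\end{proof}

We construct the measure in Section \ref{sec-measure} and prove the restriction estimate in
Section \ref{sec-restriction}. Sections \ref{sec-matrices} and \ref{sec-vectors} contain
the counting arguments, and the corollaries are proved in Section \ref{sec-cor}.

\section{Proof of Proposition \ref{prop-measure}}\label{sec-measure}

We use two results from homogeneous dynamics. The first is Dani's correspondence
\cite{dani}: $X\in\Bad(m,n)$ if and only if the set $\{a_tu_{-X}\Gamma:\ t\geq1\}$ is
relatively compact in $G/\Gamma$. The second is the effective equidistribution of expanding
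horospheres, due to Kleinbock and Margulis; see \cite[Proposition 2.4.8]{KM1} and
\cite[Section 2]{KM2}. Integrals over $G/\Gamma$ are taken with respect to the invariant
probability measure.

\begin{theorem}\label{thm-km}
There are $c_0>0$ and $\ell\geq1$, depending only on $m$ and $n$, with the following property.
Let $\phi\in C_c^\infty(\rr^{m\times n})$, and let ${\mathcal K}\subset G/\Gamma$ be compact.
Then for all $t\geq1$, all $z\in{\mathcal K}$, and all smooth $\psi$ supported in ${\mathcal K}$,
$$\Big|\int\phi(X)\psi(a_tu_{-X}z)\,dX-\int\phi\int\psi\Big|
\leq C(\phi,{\mathcal K})\,t^{-c_0}\|\psi\|_{C^\ell}.$$
\end{theorem}

\noindent{\it One step of the construction.}
Fix smooth functions $\phi,\psi$ with values in $[0,1]$, not identically zero, and supported in
$\frac14U$ and in the image of $\Omega$ in $G/\Gamma$ respectively. By Theorem \ref{thm-km},
if $L$ is large, then for each $g\in\Omega$ the set
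$$\{s\in\tfrac14U:\ a_Lu_{-s}g\sigma\in\Omega\hbox{ for some }\sigma\in\Gamma\}$$
has Lebesgue measure bounded below by a positive constant independent of $L$ and $g$.
A maximal $4/L$-separated subset of it therefore has at least $N=\lfloor c_1L^D\rfloor$ points,
where $c_1\in(0,1)$ is independent of $L$ and $g$. Define $\alpha=D-\eta$ by $N=L^\alpha$.
Then $\eta>0$, and $\eta\to0$ as $L\to\infty$. We now fix a large $L$ and write $a=a_L$.

Let $\epsilon_k=\epsilon_1k^{-2}$, where $\epsilon_1$ is much smaller than $\epsilon_0$.
Put $\caln_0=\{I\}$. For $k\geq1$, let $\caln_k$ be a maximal $\epsilon_k/2$-separated
subset of $\Omega$. Then $\#\caln_k\lesssim k^{2(m+n)^2}$, and for each $h\in\Omega$ there is
a $g'\in\caln_k$ with $|hg'^{-1}-I|\leq\epsilon_k$.

For each $g\in\caln_{k-1}$, fix $N$ separated points $s$ as above. For each of them, fix
$\sigma\in\Gamma$ with $h=au_{-s}g\sigma\in\Omega$, and then $g'\in\caln_k$ with
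$|hg'^{-1}-I|\leq\epsilon_k$. Writing $w=hg'^{-1}$, we define
\begin{equation}\label{e-step}
f=g\sigma g'^{-1}=u_s\,a^{-1}w.
\end{equation}
We regard $f$ as an edge from the vertex $(k-1,g)$ to the vertex $(k,g')$. Thus exactly $N$
edges leave each vertex. Since $f(Y)=s+L^{-1}w(Y)$, we have $f(U)\subset s+\frac{3}{2L}U$.
Hence, for the edges leaving a given vertex, the sets $f(U)$ lie in $\frac13U$ and are at
distance at least $1/L$ from each other.

\medskip
\noindent{\it Distortion.}
For $Y\in U$, the matrix $p=u_{-w(Y)}wu_Y$ fixes $0$, depends smoothly on $(w,Y)$, and equals
$I$ when $w=I$. Hence $p\in P$ and $|p-I|\leq C\epsilon_k$, where $C$ depends only on $m$ and $n$.
By (\ref{e-step}),
$$fu_Y=u_{f(Y)}\,a^{-1}p.$$
Let $F=f_1\cdots f_j$ be the product along a path of length $j$, starting at any vertex.
Iterating the last identity, we get
$$Fu_Y=u_{F(Y)}\,a^{-1}p_1\cdots a^{-1}p_j=u_{F(Y)}\,a^{-j}E,\qquad
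E=\prod_{i=1}^ja^{j-i}p_ia^{-(j-i)}.$$
The map $p\mapsto apa^{-1}$ on $P$ preserves the diagonal blocks and divides the lower left
block by $L$. Since $\sum\epsilon_k\leq2\epsilon_1$, it follows that $|E-I|\leq\epsilon_0$
if $\epsilon_1$ is small. This is (\ref{e-cocycle}), with $T=L^j$.

By (\ref{e-local}), $F$ multiplies distances in $U$ by $L^{-j}$, up to a factor of 2.
Suppose that two paths of length $j$ start at the same vertex and first differ at step $i$.
Then the corresponding images of $U$ are at distance at least
$\frac12L^{-i}\geq\frac12L^{-j}$.

\medskip
\noindent{\it The measures.}
Start at $(k,g)$ and follow a random infinite path $f_1,f_2,\dots$, choosing each edge
uniformly. The sets $f_1\cdots f_j(U)$ shrink to a point, and we let $\nu_{k,g}$ be the law of
that point. Each of these sets has mass $N^{-j}=L^{-j\alpha}$. By the separation just proved,
a ball of radius $L^{-j}$ meets $O(1)$ of them. This gives (ii), with $\mu=\nu_{0,I}$.

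Let $\calf_{k,g}$ be the set of products along paths from $(0,I)$ to $(k,g)$. By
(\ref{e-step}), such a product telescopes to $\sigma_1\cdots\sigma_kg^{-1}\in\Gamma g^{-1}$.
There are $N^k=T^\alpha$ paths of length $k$ in all, and different paths give different products.
Conditioning on the first $k$ steps gives (\ref{e-decomp}). We have now verified (i)--(iv).

It remains to locate the support. Let $X\in\mathrm{supp}\,\mu$. For each $k$ we can write
$X=F(Y)$ with $Y\in U$ and $F\in\calf_{k,g}$ for some $g$. Since $F^{-1}\in g\Gamma$,
(\ref{e-cocycle}) gives
\begin{equation}\label{e-orbit}
a_Tu_{-F(Y)}\Gamma=E\,u_{-Y}\,g\,\Gamma.
\end{equation}
The right side lies in a compact set independent of $k$. Every $t\geq1$ is within a factor
$L$ of some $T=L^k$, so $X\in\Bad(m,n)$ by Dani's correspondence. \qed

\section{A restriction estimate}\label{sec-restriction}

In this section we prove Proposition \ref{prop-restriction}. We start from the usual $L^2$
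consequence of a ball condition. If a finite measure $\sigma$ on $\rr^{m\times n}$ gives mass
$O(r^\alpha)$ to every ball of radius $r$, then
\begin{equation}\label{e-l2}
\int_{|\omega|\leq R}|\widehat\sigma(\omega)|^2\,d\omega\lesssim R^\eta\|\sigma\|,\qquad R>0.
\end{equation}
To see this, take a Schwartz function $\chi\geq0$ with $\chi\geq1$ on $U$ and with
$\widehat\chi$ compactly supported. The left side is at most
$R^D\iint|\widehat\chi(R(Y-Y'))|\,d\sigma(Y)\,d\sigma(Y')\lesssim R^{D-\alpha}\|\sigma\|$.

Let $\nu=\nu_{k,g}$ and $r=\Lambda/\rho\leq1$. Partition $U$ into $O(r^{-D})$ Borel sets $J$
of diameter at most $r$, and let $I_{F,J}$ be the contribution of $J$ to $I_F$. We will show that
\begin{equation}\label{e-cell}
\sum_{F\in\calf}|I_{F,J}|^2\lesssim\calm(\calf,\Lambda)\,\Lambda^D\,r^D\rho^\eta\,\nu(J).
\end{equation}
Since $|I_F|^2\lesssim r^{-D}\sum_J|I_{F,J}|^2$, this implies the proposition.

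Fix $J$ and a point $Y\in J$. Let $\Theta$ be a maximal $1/\Lambda$-separated subset of
$\{|\theta|\leq2\epsilon_0\}$, and let ${\mathcal W}$ be a maximal $1/r$-separated subset of
$\{|\omega|\leq2\rho\}$. Both sets have $O(\Lambda^D)$ elements. Assign to each $F\in\calf$ a
pair $(\theta_0,\omega_0)\in\Theta\times{\mathcal W}$ such that $\theta=\theta(F,Y)$ and
$\omega=\omega(F,Y)$ obey
$$|\theta-\theta_0|\leq1/\Lambda,\qquad|\omega-\omega_0|\leq1/r=\rho/\Lambda.$$
Each pair is used at most $\calm(\calf,\Lambda)$ times.

For $\theta_0\in\Theta$, let $\sigma=\sigma_{\theta_0}$ be the image of $\nu|_J$ under the map
$$Y+Z\ \mapsto\ \zeta=Z(I+\theta_0Z)^{-1}.$$
This map is bi-Lipschitz with bounded constants. Hence $\sigma$ obeys (\ref{e-l2}), has mass
$\nu(J)$, and is supported in $2rU$. Note that
$$I+\theta Z=(I+(\theta-\theta_0)\zeta)(I+\theta_0Z).$$
The phase (\ref{e-phase}) is therefore equal to
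$$\langle\omega,\zeta(I+(\theta-\theta_0)\zeta)^{-1}\rangle
=\langle\omega_0,\zeta\rangle+\Psi(\zeta/r),$$
where
$$\Psi(W)=r\langle\omega-\omega_0,W\rangle
-r^2\big\langle\omega,\ W(\theta-\theta_0)W\,(I+r(\theta-\theta_0)W)^{-1}\big\rangle.$$
We have $r|\omega-\omega_0|\leq1$, $r^2|\omega||\theta-\theta_0|\leq2r$ and
$|\theta-\theta_0|\leq4\epsilon_0$. So each derivative of $\Psi$ is bounded on $3U$,
uniformly in $F$. We multiply $e(-\Psi)$ by a fixed smooth cutoff, equal to 1 on $2U$ and
supported in $3U$, and apply Fourier inversion. This gives
$$e(-\Psi(W))=\int A_F(\tau)\,e(-\langle\tau,W\rangle)\,d\tau\quad(W\in2U),\qquad
|A_F(\tau)|\lesssim(1+|\tau|)^{-D-1}.$$
Thus $|I_{F,J}|\leq\int|A_F(\tau)|\,|\widehat\sigma(\omega_0+\tau/r)|\,d\tau$.
By the Cauchy--Schwarz inequality and a change of variables,
\begin{equation}\label{e-onecell}
|I_{F,J}|^2\lesssim r^D\int(1+r|\omega'-\omega_0|)^{-D-1}\,|\widehat\sigma(\omega')|^2\,d\omega'.
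\end{equation}

We claim that
$$\sum_{\omega_0\in{\mathcal W}}(1+r|\omega'-\omega_0|)^{-D-1}\lesssim(1+|\omega'|/\rho)^{-D-1}.$$
For $|\omega'|\leq4\rho$ this holds because ${\mathcal W}$ is $1/r$-separated. For
$|\omega'|>4\rho$ there are $O(\Lambda^D)$ terms, each of size
$O((\Lambda|\omega'|/\rho)^{-D-1})$, which proves the claim. Applying (\ref{e-l2}) with
$R=2^i\rho$, $i\geq0$, we find that the right side of (\ref{e-onecell}), summed over
$\omega_0\in{\mathcal W}$, is $O(r^D\rho^\eta\nu(J))$. We sum over $\theta_0\in\Theta$ and
multiply by $\calm(\calf,\Lambda)$ to obtain (\ref{e-cell}). \qed

\section{Proof of Proposition \ref{prop-matrices}}\label{sec-matrices}

Let $\lambda=c_0/(\ell+2D+1)$, with $c_0$ and $\ell$ as in Theorem \ref{thm-km}. We may assume
that $\Lambda=T^\lambda$ is large, since otherwise the bound is trivial. Fix $Y\in U$,
$\theta_0$ and $\omega_0$. The formulas in (\ref{e-local}) and (\ref{e-phase}) define $\theta$
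and $\omega$ as functions of $E\in P$. Near $I$, the functions $\theta$ and $\omega/\rho$ are
Lipschitz, uniformly in $\xi$. Let
$${\mathcal S}=\{E\in P:\ |E-I|\leq\epsilon_0,\ \ |\theta(E)-\theta_0|\leq1/\Lambda,\ \
|\omega(E)-\omega_0|\leq\rho/\Lambda\}.$$
We have to bound the number $M$ of $F\in\calf_{k,g}$ with $E(F,Y)\in{\mathcal S}$.

Consider the set
$$V=\{u_{Z}E\,u_{-Y}g\Gamma:\ |Z|\leq1/\Lambda,\ E\in{\mathcal S}\}\subset G/\Gamma.$$
If $E(F,Y)\in{\mathcal S}$ and $X=F(Y)+Z/T$ with $|Z|\leq1/\Lambda$, then by (\ref{e-orbit}),
$$a_Tu_{-X}\Gamma=u_{-Z}\,a_Tu_{-F(Y)}\Gamma\in V.$$
For each $F$, these $X$ form a ball of radius $(\Lambda T)^{-1}$ contained in $U$. By
Proposition \ref{prop-measure}(iii), the balls have bounded overlap. Hence
\begin{equation}\label{e-balls}
M(\Lambda T)^{-D}\lesssim\mathrm{Leb}\{X\in U:\ a_Tu_{-X}\Gamma\in V\}.
\end{equation}

Next, we show that the $O(1/\Lambda)$-neighbourhood of $V$ has measure $O(\Lambda^{-2D-1})$.
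Write
$$E_1=t^{n/(m+n)}E_1',\qquad E_2=t^{-m/(m+n)}E_2',\qquad\det E_1'=\det E_2'=1.$$
Then $(Z,\theta,t,E_1',E_2')$ are smooth coordinates for $u_ZE$ near the identity of $G$.
On the neighbourhood in question, $Z$ and $\theta$ are each confined to a ball of radius
$O(1/\Lambda)$ in a space of dimension $D$. Moreover $|\omega|$, which is comparable to $\rho$,
is confined to an interval of length $O(\rho/\Lambda)$. For fixed $E_1'$ and $E_2'$, the matrix
$\omega$ is proportional to $t$, so $t$ is confined to an interval of length $O(1/\Lambda)$.
Since Haar measure on $G$ is invariant under right translation by $u_{-Y}g$, the claim follows.

By mollifying at scale $1/\Lambda$, we obtain a smooth function $\psi\geq{\bf 1}_V$, supported
in a fixed compact set, with $\int\psi\lesssim\Lambda^{-2D-1}$ and
$\|\psi\|_{C^\ell}\lesssim\Lambda^\ell$. We apply Theorem \ref{thm-km} with $z=\Gamma$ and a
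fixed $\phi\geq{\bf 1}_U$. It shows that the right side of (\ref{e-balls}) is
$$\lesssim\Lambda^{-2D-1}+T^{-c_0}\Lambda^\ell=2\Lambda^{-2D-1}.$$
Thus $M\lesssim T^D\Lambda^{-D-1}$. \qed

\section{Badly approximable vectors}\label{sec-vectors}

We now prove Proposition \ref{prop-vectors}. Here $(m,n)=(d,1)$, so that $Y$, $\xi$, $\omega$
are column vectors and $\theta$ is a row vector. We have $a_T=\mathrm{diag}(HI_d,H^{-d})$ and
$T^d=H^{d(d+1)}$. We may assume that $H$ is large. In this case we can replace Theorem
\ref{thm-km} by direct counting, because the pieces of $\mu$ are indexed by lattice points in a box.

For $F\in\calf_{k,g}$, let $B=B(F)$ be the $(d+1)\times d$ matrix formed by the first $d$
columns of $F^{-1}$. Since $F^{-1}\in g\Gamma$, the matrix $g^{-1}B$ has integer entries.

The map $F\mapsto B(F)$ is injective on $\calf_{k,g}$. Indeed, if $B(F)=B(F')$, then
$FF'^{-1}$ lies in $\Gamma$ and fixes the first $d$ basis vectors. Hence $F=u_vF'$ with
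$v\in\zz^d$. Both $F(U)$ and $F'(U)$ lie in $\frac13U$, so $v=0$.

Fix $Y\in U$. Let $B'$ consist of the first $d$ rows of $B$, let $b$ be the last row, and put
$\bar B=B'-Yb$. By (\ref{e-cocycle}), $u_{-Y}F^{-1}=E^{-1}a_Tu_{-F(Y)}$. Comparing the first $d$
columns gives $\bar B=HE_1^{-1}$ and $b=-H\theta E_1^{-1}$. Also
$E_2=1/\det E_1=H^{-d}\det\bar B$. Together with (\ref{e-phase}), this yields
\begin{equation}\label{e-B}
b=-\theta\bar B,\qquad(\det\bar B)\,\bar B^{\top}\omega=\xi,\qquad
|H^{-1}\bar B-I|\leq2\epsilon_0.
\end{equation}
In particular, $|B|\lesssim H$.

\bigskip
\noindent{\it Proof of (a).}
Suppose that $|\theta-\theta_0|\leq1/H$ and $|\omega-\omega_0|\leq\rho/H$. Then $|\omega_0|$
is comparable to $\rho$. With $W=H^{-1}\bar B$, it follows from (\ref{e-B}) that
\begin{equation}\label{e-vol}
|b+\theta_0\bar B|\lesssim1,\qquad
\Big|(\det W)W^{\top}\omega_0-\frac{\xi}{T}\Big|\lesssim\frac{\rho}{H},\qquad
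|W-I|\leq2\epsilon_0.
\end{equation}
These conditions persist, with larger constants, if $B$ is changed by $O(1)$. The matrices $B$
lie in the lattice $g\zz^{(d+1)\times d}$, which has covolume 1 and a fundamental domain of
bounded diameter. So their number is at most the volume of a region of the form (\ref{e-vol}).

The change of variables $B\mapsto(\bar B,b)$ preserves volume. For each $\bar B$, the first
condition confines $b$ to a set of volume $O(1)$. The map $W\mapsto W'=(\det W)W$ is a
diffeomorphism of the set of matrices with positive determinant. The second condition confines
each of the $d$ columns of $W'$ to a slab of width $O(1/H)$. The volume is therefore
$O(H^{d^2}H^{-d})=O(T^dH^{-2d})$. \qed

\bigskip
At a resolution finer than $1/H$, a volume count can fail. This happens when a small integer
combination of the rows of $g^{-1}B$ is nearly parallel to $\xi$. We therefore define
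$$\kappa(F)=\inf\big\{|v|:\ v\in\zz^{d+1}\setminus\{0\},\ \
\dist\big((g^{-1}B)^{\top}v,\ \rr\xi\big)\leq1\big\}.$$
If the infimum is finite, it is attained at a primitive vector $v$.

\bigskip
\noindent{\it Proof of (\ref{e-res1}).}
Fix a primitive $v$ with $|v|\leq K\leq2H$. The vector $w=(g^{-1}B)^{\top}v\in\zz^d$ has length
$O(H|v|)$. If it is within distance 1 of the line $\rr\xi$, it can take $O(H|v|)$ values.

Given $v$ and $w$, the $j$-th column of $g^{-1}B$ is an integer vector $z$ with
$|z|\lesssim H$ and $v\cdot z=w_j$. The lattice $\zz^{d+1}\cap v^\perp$ has covolume $|v|$.
It contains $d$ independent vectors of length $O(|v|)$, namely $v_ie_j-v_je_i$ for $j\neq i$,
where $v_i\neq0$. Since $|v|\lesssim H$, there are $O(H^d/|v|)$ choices for $z$. Hence
$$\#\{\kappa\leq K\}\lesssim\sum_{\substack{v\in\zz^{d+1}\\0<|v|\leq K}}
H|v|\Big(\frac{H^d}{|v|}\Big)^d\lesssim H^{d^2+1}K^2=T^dK^2H^{1-d}.\qed$$

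\bigskip
\noindent{\it Proof of (\ref{e-res2}).}
Let $\Lambda=HK$, and consider the $F$ with $\kappa(F)>K$, $|\theta-\theta_0|\leq1/\Lambda$ and
$|\omega-\omega_0|\leq\rho/\Lambda$. The number $t=H^{-d}\det\bar B$ lies in $[1/2,2]$. We split
these $F$ into $O(\Lambda)$ classes, on each of which $t$ varies by at most $1/\Lambda$.
It suffices to show that each class has $O(T^d\Lambda^{-2d})$ elements.

Fix an element $F_*$ of a class, with data $B_*$, $\theta_*$, $\omega_*$. Writing
$z=(z',z'')\in\rr^d\times\rr$, define $\ell_1,\ell_2\in\rr^{d+1}$ by
$$\ell_1\cdot z=z''+\theta_*(z'-z''Y),\qquad
\ell_2\cdot z=\rho^{-1}\omega_*\cdot(z'-z''Y).$$
Both vectors have length comparable to 1. They are uniformly transversal, because
$\ell_1\cdot(Y,1)=1$ and $\ell_2\cdot(Y,1)=0$. Let $\ell_3,\dots,\ell_{d+1}$ be an orthonormal
basis of their orthogonal complement. By (\ref{e-B}), every $F$ in the class obeys
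$$B^{\top}\ell_1=O(1/K),\qquad B^{\top}\ell_2=\frac{H\xi}{t|\xi|}+O(1/K),$$
and both error terms vanish for $F=F_*$. Consequently, each column $z$ of $B-B_*$ is a point of
$g\zz^{d+1}$ with
\begin{equation}\label{e-slab}
|\ell_1\cdot z|,\ |\ell_2\cdot z|\leq C/K,\qquad|\ell_i\cdot z|\leq CH\quad(i\geq3).
\end{equation}

We count these points by Poisson summation. Let $c>0$ be a small constant. Choose a Schwartz
function $\varphi\geq0$ on $\rr$ with $\varphi\geq1$ on $[-C,C]$ and with $\widehat\varphi$
supported in $[-c,c]$. Put
$$\Phi(z)=\varphi(K\ell_1\cdot z)\,\varphi(K\ell_2\cdot z)\prod_{i\geq3}\varphi(H^{-1}\ell_i\cdot z).$$
Then $\widehat\Phi$ is supported on the vectors $\sum s_i\ell_i$ with $|s_1|,|s_2|\leq cK$ and
$|s_i|\leq c/H$ for $i\geq3$. Suppose that a non-zero point $(g^{-1})^{\top}v$, $v\in\zz^{d+1}$,
of the dual lattice had this form. Then $|v|\lesssim cK$, and
$$(g^{-1}B_*)^{\top}v=\sum_is_iB_*^{\top}\ell_i\in\rr\xi+O(c),$$
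where the implicit constants do not depend on $c$. For small $c$, this contradicts
$\kappa(F_*)>K$. Only the zero frequency remains, so the number of solutions of (\ref{e-slab})
is at most
$$\sum_{z\in g\zz^{d+1}}\Phi(z)=\int\Phi\lesssim H^{d-1}K^{-2}=H^{d+1}\Lambda^{-2}.$$
The $d$ columns of $B-B_*$ determine $F$. Hence the class has
$O((H^{d+1}\Lambda^{-2})^d)=O(T^d\Lambda^{-2d})$ elements. \qed

\section{Proofs of the corollaries}\label{sec-cor}

In this section the implicit constants may also depend on the measure and on the other fixed data.

\begin{proof}[Proof of Corollary \ref{cor-dim}]
The lower bounds follow from Theorem \ref{thm-main}. For the upper bound, suppose that $\mu$ is
supported on a compact subset of $\Bad(m,n)$ and obeys (B) with $\beta>2mn/(m+n)$. Decreasing
$\beta$ if necessary, we may assume that $\beta<2m$.

For each $c$, the set of $X$ obeying (\ref{e-bad}) is closed. By Baire's theorem, one of these
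sets contains a non-empty relatively open subset of $\mathrm{supp}\,\mu$. Multiplying $\mu$ by a
smooth bump function preserves (B). So, after normalizing, we may assume that (\ref{e-bad})
holds on $\mathrm{supp}\,\mu$ with a fixed $c$.

Let $Q$ be a large integer, $q=Qe_1$ and $\delta=\frac12c^{1/m}Q^{-n/m}$. Let $\varphi$ be a
smooth function of integral 1, supported in the unit ball of $\rr^m$. On $\mathrm{supp}\,\mu$ we have
$$0=\delta^{-m}\sum_{p\in\zz^m}\varphi\Big(\frac{Xq-p}{\delta}\Big)
=\sum_{h\in\zz^m}\widehat\varphi(\delta h)\,e(\langle hq^{\top},X\rangle).$$
Integrating against $\mu$ and separating the term $h=0$, we get
$$1\lesssim\sum_{h\neq0}|\widehat\varphi(\delta h)|\,(Q|h|)^{-\beta/2}
\lesssim Q^{-\beta/2}\delta^{\beta/2-m}\lesssim Q^{\,n-\frac{\beta(m+n)}{2m}}.$$
The last exponent is negative, which is a contradiction for large $Q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-normal}]
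Let $\mu$ be as in Theorem \ref{thm-main}, with $\beta>0$. For an integer $b\geq2$ and a non-zero
$h\in\zz^{m\times n}$, (B) gives
$$\int\Big|\frac1J\sum_{j=1}^Je(\langle h,b^jX\rangle)\Big|^2d\mu(X)
\leq\frac1{J^2}\sum_{i,j=1}^J|\whm((b^i-b^j)h)|\lesssim\frac1J.$$
These bounds are summable along the squares, so the averages tend to 0 along the squares for
$\mu$-almost every $X$. The same then holds along all integers $J$, because the summands are
bounded and the ratio of consecutive squares tends to 1. (This is the argument of Davenport,
Erd\H{o}s and LeVeque \cite{DEL}.) By Weyl's criterion, the set in the corollary has full
$\mu$-measure. By (A), its Hausdorff dimension is at least $\alpha_0$, and $\alpha_0<mn$ is arbitrary.
\end{proof}

\end{document}
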